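# GENERIC PROJECTIONS AND THE EISENBUD–GOTO CONJECTURE

Claude

*Autonomous unpublished manuscript*

## Introduction

A general linear section or projection of a variety can be studied by giving indeterminate coefficients $u$ to the linear forms involved. The theory of specializations was begun by Krull [Kr], applied to hyperplane sections by Seidenberg [S], and extended to modules by Nhi and Trung [N-T]. It shows that the homological properties of the generic object over $k(u)$ survive almost all substitutions $u\to\alpha$. It does not say what these properties are. For projections, this question is closely tied to the problem of bounding the equations and syzygies of a variety.

Let $X\subset\mathbb P^r$ be a nondegenerate variety of dimension $n$, codimension $e$ and degree $d$. Eisenbud and Goto [E-G] conjectured that the Castelnuovo–Mumford regularity of its ideal satisfies
$$\operatorname{reg}X\le d-e+1.\tag{EG}$$
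This was proved for curves by Gruson, Lazarsfeld and Peskine [G-L-P], and for smooth surfaces by Lazarsfeld [L1], following Pinkham [P]. McCullough and Peeva [M-P] showed that it is false for arbitrary singular varieties, and Han and Kwak [H-K] found counterexamples among surfaces.

The next cases have remained open. For smooth threefolds, Kwak obtained the bound $d-e+2$ [Kw1], and (EG) in codimension two [Kw2]; see also Ran [R1] for $r\ge 9$. Niu and Park [N-P2] extended the bound $d-e+2$ to threefolds with rational singularities. For normal surfaces, Niu [N] proved (EG) when the singularities are rational, Gorenstein elliptic or log canonical. For scrolls over curves, (EG) was asserted by Bertin [Be], but the later work [N-P1] establishes only a bound with an extra term depending on the genus. A survey can be found in the introduction of [K-P].

The aim of this paper is to prove (EG), in characteristic zero, for

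- all smooth threefolds, and more generally all threefolds with rational singularities;
- all normal surfaces;
- all smooth scrolls over curves, of any dimension.

Lazarsfeld's method projects $X$ to $\mathbb P^{n+1}$. It gives the sharp bound if every fiber imposes independent conditions on quadrics. Any other fiber, such as four collinear points, requires generators of higher degree, and each of these weakens the bound. We avoid adding them by using a structure which the generic projection has and its specializations lack, namely the derivations $\partial/\partial u$. Combined with Euler's formula, they carry a vanishing theorem from the quadratic generators to those of higher degree without any loss. In particular, isolated bad fibers do no harm, however complicated they are. The method gives a criterion in every dimension, but it does not settle (EG) for all smooth varieties of dimension at least four.

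There are four sections.

In Section 1 we filter the structure sheaf by means of the generic projection and differentiate with respect to $u$. The main result is a criterion for the surjectivity of $H^0(\mathcal O_{\mathbb P^r}(t))\to H^0(\mathcal O_X(t))$ (Theorem 1.3).

In Section 2 we adapt Lazarsfeld's construction to maps which are not surjective. We obtain (EG) for Cohen–Macaulay varieties satisfying Kodaira vanishing when only finitely many fibers are linearly dependent (Corollary 2.4).

In Section 3 we apply this to normal surfaces (Theorem 3.2) and to scrolls (Theorem 3.3).

In Section 4 we deal with curves of dependent fibers and prove (EG) for threefolds (Theorem 4.4 and Corollary 4.5).

Throughout, $k$ is an algebraically closed field of characteristic zero, and $X\subset\mathbb P^r_k$ is reduced, irreducible and nondegenerate, with $n\ge1$. Since (EG) is trivial for hypersurfaces, we assume $e\ge2$. We put $m=d-e\ge 1$. A sheaf $G$ is $t$-regular if $H^i(G(t-i))=0$ for all $i>0$. Thus (EG) says that forms of degree $m$ surject onto $H^0(\mathcal O_X(m))$ and that $\mathcal O_X$ is $m$-regular. For the basic properties of regularity we refer to [L2, §1.8].

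## 1. Differentiation of generic projections

Write the coordinates of $\mathbb P^r$ as $x_0,\dots,x_{n+1},w_1,\dots,w_{e-1}$. Let $u=(u_{il})$ be a family of indeterminates, let $K$ be an algebraic closure of $k(u)$, and put
$$y_i=x_i+\sum_l u_{il}w_l,\qquad i=0,\dots,n+1.$$
Regularity is unchanged by field extension, so we also write $X$ for $X_K$. Its ideal $I\subset K[x,w]=K[y,w]$ is generated by elements of $k[x,w]$. The linear space $\Sigma=\{y_0=\dots=y_{n+1}=0\}$ is generic of codimension $n+2$, hence disjoint from $X$.

**Definition.** The *generic projection* of $X$ is the finite morphism
$$\pi=(y_0:\dots:y_{n+1}):X\longrightarrow P=\mathbb P^{n+1}_K.$$
A finite scheme $Z\subset\mathbb P^r$ is *dependent* if the linear forms do not surject onto $H^0(\mathcal O_Z(1))$. We denote by $\Gamma\subset P$ the set of points whose fiber is dependent.

Put $\mathcal O=\mathcal O_P$ and $M=\pi_*\mathcal O_X$, and let $V$ be the $K$-span of the $w_l$. Let $E_j$ and $M_j$ be the kernel and the image of the natural map
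$$F_j=\bigoplus_{i=0}^{j}S^iV\otimes\mathcal O(-i)\longrightarrow M.$$
Then $M_j=M$ for large $j$. By Nakayama's lemma, $\Gamma=\operatorname{Supp}(M/M_1)$.

**Remark.** The sheaf $M/M_1$ comes from a finitely generated graded $k(u)[y]$-module. A finite presentation of this module is defined over a localization of $k[u]$. So its specialization in the sense of [N-T] is, for almost all $\alpha$, the corresponding module for the projection obtained from $u\to\alpha$. Specialization preserves dimension for almost all $\alpha$ [N-T, Theorem 3.4]. Hence $\dim\Gamma$ is also the dimension of the locus of dependent fibers of a general projection over $k$.

Let $J_j\subset K[y]\otimes S^jV$ consist of the parts of $w$-degree $j$ of those elements of $I$ which have $w$-degree at most $j$. For $e=2$ these are Green's partial elimination ideals [G]. Grade $J_j$ by total degree, let $\mathcal J_j$ be the associated sheaf on $P$, and put $Q_j=M_j/M_{j-1}$. There are exact sequences
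$$0\longrightarrow E_{j-1}\longrightarrow E_j\longrightarrow\mathcal J_j\longrightarrow0,\tag{1}$$
$$0\longrightarrow\mathcal J_j\longrightarrow S^jV\otimes\mathcal O(-j)\longrightarrow Q_j\longrightarrow0.\tag{2}$$

The next lemma is an infinitesimal form of the familiar invariance of generic initial ideals under triangular changes of coordinates; compare [G].

**Lemma 1.1.** *If $g\in J_j$ and $w\in V$, then $wg$ and $w\,\partial g/\partial y_i$ belong to $J_{j+1}$ for all $i$.*

*Proof.* The assertion on $wg$ is clear. For the other we may assume $w=w_l$. Extend $\partial/\partial u_{il}$ to $K$, and then to a derivation $D$ of $K[x,w]$ which kills all the variables $x$ and $w$. Since $I$ is defined over $k$, we have $D(I)\subset I$. In the variables $y,w$,
$$D=D'+w_l\frac{\partial}{\partial y_i},$$
where $D'$ acts only on the coefficients. If $f\in I$ has $w$-degree at most $j$ and $g$ is its part of $w$-degree $j$, then $Df$ has $w$-degree at most $j+1$. Its part of $w$-degree $j+1$ is $w_l\,\partial g/\partial y_i$. ∎

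**Lemma 1.2.** *Let $1\le j\le t+2$ and assume $H^1(\mathcal J_{j-1}(t))=0$. Then, for every $w\in V$, the multiplication map*
$$w:H^1(\mathcal J_{j-1}(t-1))\longrightarrow H^1(\mathcal J_j(t))$$
*is zero.*

*Proof.* We use the Čech complexes of the standard covering of $P$. By Lemma 1.1 and the quotient rule, $w\,\partial/\partial y_i$ maps each localization of $J_{j-1}$ into the corresponding localization of $J_j$. It preserves the total degree. Hence it defines a map from the Čech complex of $\mathcal J_{j-1}(t)$ to that of $\mathcal J_j(t)$.

Let $g$ be a $1$-cocycle of $\mathcal J_{j-1}(t-1)$. Its components have degree $t-j$ in $y$, so Euler's formula gives
$$\sum_{i=0}^{n+1}w\,\frac{\partial(y_ig)}{\partial y_i}=(t-j+n+2)\,wg.$$
By assumption every $y_ig$ is a coboundary. Therefore so is the left side. Since $t-j+n+2>0$, the cocycle $wg$ is a coboundary. ∎

**Theorem 1.3.** *Let $t\ge1$. Assume that*

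(i) *$H^1(E_2(t))=H^2(E_1(t))=0$;*

(ii) *$M/M_2$ has finite support;*

(iii) *the multiplication map $V\otimes H^0(Q_2(t-1))\to H^0(Q_3(t))$ is surjective.*

*Then every section of $\mathcal O_X(t)$ is the restriction of a form of degree $t$.*

*Proof.* The map $V\otimes H^0(Q_{j-1}(t-1))\to H^0(Q_j(t))$ is surjective for all $j\ge3$. For $j=3$ this is (iii). For $j\ge4$ it is induced by a surjection of sheaves with finite support.

We show by induction that $H^1(\mathcal J_j(t))=0$ for $2\le j\le t+2$. The case $j=2$ follows from (i) and (1). For $j\ge3$, the connecting maps of (2) give a commutative diagram
$$\begin{array}{ccc}
V\otimes H^0(Q_{j-1}(t-1))&\longrightarrow&H^0(Q_j(t))\\
\downarrow&&\downarrow\\
V\otimes H^1(\mathcal J_{j-1}(t-1))&\longrightarrow&H^1(\mathcal J_j(t)).
\end{array}$$
The upper map is surjective. The right map is surjective because line bundles on $P$ have no $H^1$. The lower map is zero by Lemma 1.2. Hence $H^1(\mathcal J_j(t))=0$.

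For $j=t+2$, sequence (2) now gives $H^0(Q_{t+2}(t))=0$. As $Q_{t+2}$ has finite support, it is zero. Then $Q_j=0$ for all $j\ge t+2$, so $M_{t+2}=M$. By (i) and (1) we also have $H^1(E_{t+2}(t))=0$. Thus $H^0(F_{t+2}(t))\to H^0(M(t))$ is surjective, and its source is the space of forms of degree $t$. ∎

## 2. Regularity of quadratic relations

In this section we assume:

$(*)$ *$X$ is locally Cohen–Macaulay and $H^i(\mathcal O_X(-i))=0$ for $0<i<n$.*

For a subspace $U\subset S^2V$ put $F_U=F_1\oplus(U\otimes\mathcal O(-2))$. Let $E_U$ and $C_U$ be the kernel and the cokernel of $F_U\to M$. For $U=0$ these are $E_1$ and $M/M_1$. For $U=S^2V$ they are $E_2$ and $M/M_2$.

When $C_U=0$, the next two lemmas are Lazarsfeld's argument [L1]. The use of complexes which are exact only outside a small set goes back to [G-L-P].

**Lemma 2.1.** *There are coherent sheaves $G_U$ on $P$ with the following properties.*

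(i) *$G_U$ has a locally free resolution of length one, and $\det G_U=\mathcal O(m-1)$.*

(ii) *$\mathcal Hom(G_U,\mathcal O)=E_U(2)$ and $\mathcal Ext^1(G_U,\mathcal O)=C_U(2)$.*

(iii) *$G_U$ is $0$-regular.*

(iv) *If $\dim U=1$, there is an exact sequence $0\to\mathcal O\to G_U\to G_0\to0$, where $G_0$ corresponds to the zero subspace.*

*Proof.* Choose a surjection $L_0\to M$ from a sum of line bundles which contains $F_2$, with its given map to $M$, as a direct summand. Since $M$ is Cohen–Macaulay of codimension one, the kernel $L_1$ is locally free of the same rank as $L_0$. In particular $L_0^*\to L_1^*$ is injective. Define $G_U$ by the exact sequence
$$0\longrightarrow L_0^*\longrightarrow L_1^*\oplus F_U^*\longrightarrow G_U(2)\longrightarrow0.$$
Then (iv) is clear. The complex $L_1\oplus F_U\to L_0$ is quasi-isomorphic to the complex $\mathbf C=[F_U\to M]$, placed in degrees $0$ and $1$. This proves (ii).

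The Hilbert polynomial of $M$ shows that $c_1(L_0)-c_1(L_1)=d$. Since $G_U$ and $F_U$ have the same rank,
$$c_1(G_U)=d+c_1(F_U^*(-2))=d-2-(e-1)=m-1.$$
This proves (i).

For $1\le i\le n+1$, Serre duality identifies $H^i(G_U(-i))^*$ with the hypercohomology group $\mathbb H^j(\mathbf C(1-j))$, where $j=n+1-i$. For $j=0$ this group is the kernel of $H^0(F_U(1))\to H^0(\mathcal O_X(1))$, which is zero since $X$ is nondegenerate. For $1\le j\le n$ we have $H^j(F_U(1-j))=0$, so the group is the cokernel of
$$H^{j-1}(F_U(1-j))\longrightarrow H^{j-1}(\mathcal O_X(1-j)).$$
This cokernel is zero for $j=1$ because $H^0(\mathcal O_X)=K$, and for $j\ge2$ by $(*)$. ∎

Let $0\to A\to B\to G\to0$ be a locally free resolution of a sheaf $G$ of rank $\rho$. Exterior multiplication $\bigwedge^\rho B\otimes\det A\to\det B$ induces a map $\bigwedge^\rho G\to\det G$. It is given by the maximal minors of $A\to B$. Therefore
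$$\operatorname{Im}\Big(\bigwedge\nolimits^\rho G\to\det G\Big)=\operatorname{Fitt}_0\big(\mathcal Ext^1(G,\mathcal O)\big)\cdot\det G.\tag{3}$$
Moreover, $G$ is locally free outside the support of $\mathcal Ext^1(G,\mathcal O)$.

**Lemma 2.2.** *If $\dim\operatorname{Supp}C_U\le1$, then $H^i(E_U(t))=0$ for $i\ge2$ and $t\ge m+1-i$. If $C_U$ has finite support, the same holds for $i=1$.*

*Proof.* Put $G=G_U$ and $\rho=\operatorname{rank}G$. We first show that $N\otimes G$ is $0$-regular for every $0$-regular sheaf $N$.

The sheaf $N$ has a resolution whose $b$-th term is a sum of copies of $\mathcal O(-b)$. Tensor it with $G$ to get a complex $\mathbf T$. Since $G$ is $0$-regular, $\mathbb H^i(\mathbf T(-i))=0$ for $i>0$. The higher homology sheaves of $\mathbf T$ have support of dimension at most one. So the hypercohomology spectral sequence shows that $H^i((N\otimes G)(-i))$ is a quotient of $\mathbb H^i(\mathbf T(-i))$, and hence is zero.

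It follows that the tensor powers of $G$ are $0$-regular. In characteristic zero the exterior powers are direct summands of these, so they are $0$-regular too. Now the natural map
$$\bigwedge\nolimits^{\rho-1}G\longrightarrow\mathcal Hom(G,\det G)=E_U(m+1)$$
is an isomorphism outside $\operatorname{Supp}C_U$. Its kernel and cokernel are supported there. Consequently every twist of this map is surjective on $H^i$ for $i\ge2$, and also on $H^1$ if that support is finite. ∎

**Theorem 2.3.** *Let $X$ satisfy $(*)$. Assume that $\dim\Gamma\le1$, that $M/M_2$ has finite support, and that*
$$V\otimes H^0(Q_2(m-1))\longrightarrow H^0(Q_3(m))$$
*is surjective. Then $\operatorname{reg}X\le d-e+1$.*

*Proof.* By Lemma 2.2, $H^2(E_1(m))=0$ and $E_2$ is $(m+1)$-regular. By Theorem 1.3, forms of degree $m$ surject onto $H^0(\mathcal O_X(m))$.

For $1\le i\le n$, the group $H^i(M_2(m-i))$ embeds in $H^{i+1}(E_2(m-i))=0$. It surjects onto $H^i(M(m-i))$ because $M/M_2$ has finite support. Hence $\mathcal O_X$ is $m$-regular. ∎

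**Corollary 2.4.** *If $X$ satisfies $(*)$ and $\Gamma$ is finite, then $\operatorname{reg}X\le d-e+1$.*

*Proof.* The sheaves $M/M_2$, $Q_2$ and $Q_3$ have finite support, and $V\otimes Q_2(-1)\to Q_3$ is surjective. So Theorem 2.3 applies. ∎

## 3. Regularity of normal surfaces and scrolls

We need information only on the general fiber over a component of $\Gamma$. The following is a special case of Mather's transversality theorem [Ma]. Since $X$ may be singular, we include a proof. It is the argument of [Ma] and [B-E], expressed in terms of derivations.

**Lemma 3.1.** *Let $Y\subset P$ be a subvariety of dimension $h$. Assume that the fiber over a general point of $Y$ lies in the smooth locus of $X$ and has length at least three. Then $h\le n-2$. If $h=n-2$, this fiber consists of three reduced points, and the three corresponding branches of $\pi(X)$ meet transversally.*

*Proof.* Let $K'$ be an algebraic closure of $K(Y)$. After renumbering, the generic point of $Y$ gives a $K'$-point $(1:q_1:\dots:q_{n+1})$. Its fiber $Z\subset X_{K'}$ is defined by the components of
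$$f=(y_1/y_0-q_1,\dots,y_{n+1}/y_0-q_{n+1}).$$
Since $X$ is defined over $k$, every $k$-derivation of $K'$ acts on the structure sheaf of $X_{K'}$. Let $N$ be the quotient of $\mathcal O_Z^{n+1}$ by the submodule generated by the vectors $\delta f$, where $\delta$ runs over these derivations and over the local $K'$-linear derivations.

For $i\ge1$, extend $\partial/\partial u_{il}$ to a derivation $D$ of $K'$. Then
$$Df=(w_l/y_0)\,\varepsilon_i-(Dq_1,\dots,Dq_{n+1}),$$
where $\varepsilon_i$ is the $i$-th unit vector. So the image of $(K')^{n+1}$ in $N$ is stable under multiplication by the functions $w_l/y_0$. These generate the $K'$-algebra $\mathcal O_Z$. Hence $(K')^{n+1}\to N$ is surjective. The $K$-derivations of $K'$ give an $h$-dimensional subspace of its kernel. Therefore
$$\dim_{K'}N\le n+1-h.\tag{4}$$

Now let $z\in Z$ and put $b=\min(3,\operatorname{length}\mathcal O_{Z,z})$. Choose a quotient ring $B$ of $\mathcal O_{Z,z}$ of length $b$. In suitable formal coordinates on $X_{K'}$ at $z$, we have $B=K'[[t_1,\dots,t_n]]/\mathfrak c$, where
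$$\mathfrak c=(t_1^b,t_2,\dots,t_n)\quad\text{or}\quad\mathfrak c=(t_1,t_2)^2+(t_3,\dots,t_n).$$
Each $\delta$ is the sum of a combination of the $\partial/\partial t_i$ and a derivation acting only on the coefficients. The latter preserves the monomial ideal $\mathfrak c$, which contains the components of $f$. So $N_z\otimes B$ is the cokernel of the Jacobian map $B^n\to B^{n+1}$.

This cokernel has length at least $b$. If $b>1$, it has length at least $b+1$: the derivation $t_1\partial/\partial t_1$ preserves $\mathfrak c$, so $(t_1,0,\dots,0)$ is a nonzero element of the kernel.

Summing over $z$, we get $\dim N\ge3$, with equality only if $Z$ consists of three reduced points. By (4), $h\le n-2$. If $h=n-2$, then $N$ is the sum of the normal lines of the three branches. The surjectivity of $(K')^{n+1}\to N$ means that these branches are transversal. The same then holds over a general point of $Y$. ∎

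**Theorem 3.2.** *If $X$ is a normal surface, then $\operatorname{reg}X\le d-e+1$.*

*Proof.* A normal surface is Cohen–Macaulay. In characteristic zero, the inverse of an ample line bundle on a normal projective surface has no $H^1$ [Mu]. So $(*)$ holds.

Only finitely many fibers meet the singular locus, and a dependent scheme has length at least three. By Lemma 3.1, $\Gamma$ is finite. Now apply Corollary 2.4. ∎

**Theorem 3.3.** *Let $X=\mathbb P(\mathcal E)\subset\mathbb P^r$ be a smooth scroll over a smooth curve $B$. Then $\operatorname{reg}X\le d-e+1$.*

*Proof.* Let $W\subset H^0(\mathcal E)$ be the space of linear forms, and let $D$ be an effective divisor on $B$. A nonzero functional $\lambda$ on $H^0(\mathcal E|_D)$ determines a quotient of $\mathcal E|_D$, obtained by dividing by the largest submodule contained in $\ker\lambda$. This quotient is dual to the cyclic module generated by $\lambda$, so it is invertible on a subdivisor of $D$. It therefore defines a subscheme $Z_\lambda\subset X$ of length at most $\deg D$, and $\lambda$ factors through $H^0(\mathcal O_{Z_\lambda}(1))$. Schemes of length at most two are not dependent. Hence $W\to H^0(\mathcal E|_D)$ is surjective whenever $\deg D=2$. In particular $r\ge2n-1$.

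Suppose $r=2n-1$, and fix $b\in B$. The kernel of $W\to\mathcal E|_b$ has dimension $n$ and generates $\mathcal E(-b)$. So $\mathcal E(-b)$ is trivial and $d=n=e+1$. Then $X$ has minimal degree and is $2$-regular [E-G].

Suppose $r\ge2n$. Condition $(*)$ holds by Kodaira's theorem, so it suffices to show that $\Gamma$ is finite. Since $\Sigma\cap X=\emptyset$, the projection embeds each ruling linearly. Thus each fiber of $\pi$ meets each ruling in at most one reduced point, and so embeds in $B$.

A dependent fiber contains a minimal dependent subscheme $Z$. It has some length $l\ge3$ and spans a $\mathbb P^{l-2}$. By minimality $Z=Z_\lambda$, where $D$ is the image of $Z$ in $B$ and $\lambda$ annihilates $W$.

The map $W\to H^0(\mathcal E|_D)$ has rank at least $2n$ for all $D$ of degree $l$. For general $D$ its rank is at least $2n+1$, because $X$ is not contained in the span of two rulings. So the pairs $(D,[\lambda])$ with $\lambda(W)=0$ form a family of dimension at most
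$$\max\{\,l+ln-(2n+1)-1,\ (l-1)+ln-2n-1\,\}=(l-2)(n+1).$$
If $Z$ lies in a fiber, the $n+2$ forms defining the center have rank at most one on the span of $Z$. For fixed $Z$, this is a condition of codimension $(l-2)(n+1)$ on the center. So for the generic center there are only finitely many such $Z$ of each length. The lengths of the fibers are bounded, hence $\Gamma$ is finite. ∎

## 4. Regularity of threefolds

In this section $n=3$, so $P=\mathbb P^4$. We assume that $X$ satisfies $(*)$ and that a general hyperplane section of $X$ has at most rational singularities. In particular $\dim\operatorname{Sing}X\le1$.

The set $\Gamma$ may now contain curves, which come from trisecant lines. We begin with a classical focal estimate; compare [R2] and [B-E, Theorem 1.5].

**Lemma 4.1.** *The lines containing three distinct points of $X$ sweep out a set of dimension at most five. Consequently only finitely many points of $\Sigma$ lie on such lines.*

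*Proof.* Let $T$ be an irreducible family of triples of distinct collinear points of $X$, whose lines sweep out a set of dimension $t\ge4$. Take a general triple $p=(p_1,p_2,p_3)$, with line $L$. By generic smoothness, the map describing the first order motion of $L$,
$$T_pT\otimes\mathcal O_L\longrightarrow N_{L/\mathbb P^r}=\mathcal O_L(1)^{r-1},$$
has generic rank $t-1$. At the point $p_i$ it factors through the differential of $p_i:T\to X\subset\mathbb P^r$, so its rank there is at most three.

A nonzero minor of size $t-1$ is therefore a binary form of degree $t-1$ which vanishes to order at least $t-4$ at three points. Hence $3(t-4)\le t-1$, that is, $t\le5$. The last assertion follows because the swept set is defined over $k$ and $\Sigma$ is generic of codimension five. ∎

Put $C=(M/M_1)(2)$.

**Lemma 4.2.** *We have $\dim\Gamma\le1$. There is $w\in V$ such that the following holds for every curve $Y\subset\Gamma$, with generic point $\eta$ and normalization $\nu:\widetilde Y\to P$.*

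(i) *$C_\eta$ has length one and is generated by $w^2$.*

(ii) *There is a surjection $\nu^*C\to\mathcal O_{\widetilde Y}$.*

*Proof.* We first show that $\Gamma$ does not contain the image of a curve of $\operatorname{Sing}X$. Let $p$ be a general point of such a curve. The fiber through $p$ is cut out on $X$ by four general linear forms vanishing at $p$. It is supported at $p$, since the image of $X$ under projection from $p$ has dimension at most three.

The first of these forms defines a general hyperplane section of $X$. Its local ring at $p$ is a rational surface singularity, so it has minimal multiplicity [A]. Its maximal ideal therefore satisfies $\mathfrak m^2=(a,b)\mathfrak m$ for two general linear forms $a,b$ vanishing at $p$. So the fiber lies in the first infinitesimal neighborhood of $p$, and it is not dependent.

Lemma 3.1 now applies to every component $Y$ of $\Gamma$ of positive dimension. It shows that $Y$ is a curve, and that the general fiber over $Y$ consists of three reduced points with transversal branches. These points are collinear, since the fiber is dependent. Their line meets $\Sigma$ in a point $o_Y$, which by Lemma 4.1 does not vary with the fiber. Choose $w\in V$ with $w(o_Y)\ne0$ for all $Y$.

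(i) Let $R$ be the completed local ring of $P$ at a general point of $Y$, where we may assume $y_0\neq0$. Then
$$M\otimes R=R/(h_1)\oplus R/(h_2)\oplus R/(h_3),$$
and by transversality $h_1,h_2,h_3$ generate the ideal of $Y$. The function $w/y_0$ takes distinct values at the three points. Lift it to $(c_1,c_2,c_3)\in R^3$.

The differences $c_i-c_j$ are units. So the quotient of $R^3$ by $(1,1,1)$ and $(c_1,c_2,c_3)$ is free of rank one. It is generated by each unit vector, and also by $(c_1^2,c_2^2,c_3^2)$. Hence the quotient of $M\otimes R$ by $1$ and $w/y_0$ is $R/(h_1,h_2,h_3)$, generated by $(w/y_0)^2$. Since $C\otimes R$ is a quotient of this module and $C_\eta\ne0$, we obtain (i).

(ii) Let $\mathcal A$ be $\nu^*M$ modulo torsion. It is a locally free $\mathcal O_{\widetilde Y}$-algebra of rank three, and its unit spans a subbundle.

If $v\in V$ vanishes at $o_Y$, then $v/y_0$ is constant on the general fiber over $Y$. Thus $v$, as a section of $\mathcal A(1)$, lies in $\mathcal O_{\widetilde Y}(1)$. So $w$ alone generates $\mathcal A$ as an algebra. By the Cayley–Hamilton theorem, $1,w,w^2$ give an isomorphism
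$$\mathcal A\cong\mathcal O_{\widetilde Y}\oplus\mathcal O_{\widetilde Y}(-1)\oplus\mathcal O_{\widetilde Y}(-2).$$
The image of $\nu^*F_1$ is the sum of the first two summands. Projection onto the third gives (ii). ∎

Fix $w$ as in Lemma 4.2 and put
$$\mathfrak a=\operatorname{Fitt}_0(C)\ \subset\ \mathfrak b=\operatorname{Fitt}_0(C/\mathcal Ow^2).$$
By Lemma 4.2 (i), $\mathcal O/\mathfrak b$ has finite support.

**Proposition 4.3.** *$H^1((\mathfrak b/\mathfrak a)(t))=0$ for $t\ge m-5$.*

*Proof.* We may assume that $\Gamma$ contains a curve. Let $G=G_0$ and $G'=G_{Kw^2}$ be the sheaves of Lemma 2.1. Put $\rho=\operatorname{rank}G$ and $\Lambda=\bigwedge^{\rho+1}G$. The sheaf $\Lambda$ is supported on $\Gamma$. Lemma 2.1 (iv) gives an exact sequence
$$\bigwedge\nolimits^\rho G\longrightarrow\bigwedge\nolimits^{\rho+1}G'\longrightarrow\Lambda\longrightarrow0.$$
By (3), the images of the first two terms in $\det G=\det G'=\mathcal O(m-1)$ are $\mathfrak a(m-1)$ and $\mathfrak b(m-1)$. So $\Lambda$ surjects onto $(\mathfrak b/\mathfrak a)(m-1)$. Since $\dim\Gamma=1$, it suffices to prove that $H^1(\Lambda(s))=0$ for $s\ge-4$.

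Put $\Lambda^\vee=\mathcal Ext^3(\Lambda,\mathcal O)$. The lower Ext sheaves vanish, and $\Lambda^\vee$ has no nonzero subsheaf with finite support. By Serre duality,
$$H^1(\Lambda(s))^*=H^0(\Lambda^\vee(-s-5)).$$
Negative line bundles on a smooth curve have no sections. It is therefore enough to construct an injection
$$\Lambda^\vee\longrightarrow\bigoplus_Y\nu_*\mathcal O_{\widetilde Y},\tag{5}$$
where $Y$ runs over the curves in $\Gamma$.

Let $\eta$ be the generic point of such a curve, and let $(R,\mathfrak m,\kappa)$ be the local ring of $P$ at $\eta$. It is regular of dimension three. Since $\mathcal Ext^1(G,\mathcal O)_\eta=C_\eta\cong\kappa$, the minimal resolution of $G_\eta$ has the form
$$0\longrightarrow R\overset{z}{\longrightarrow}R^{\rho+1}\longrightarrow G_\eta\longrightarrow0,\tag{6}$$
where the entries of $z$ generate $\mathfrak m$. In particular $\Lambda_\eta\cong\kappa$.

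The class of $z$ modulo $\mathfrak m^2$ embeds $(\mathfrak m/\mathfrak m^2)^*$ as a three-dimensional subspace of $G\otimes\kappa=\kappa^{\rho+1}$. The sheaf $G$ is $0$-regular, hence globally generated. So we can choose $\rho-2$ global sections $g_1,\dots,g_{\rho-2}$ which span a complement of this subspace for each of the finitely many points $\eta$. The quotient of $R^{\rho+1}$ by lifts of these sections is then $R^3$, and the image $\bar z$ of $z$ in it is a regular system of parameters.

Let $0\to A\to B\to G\to0$ be a locally free resolution on $P$. Consider its third exterior power
$$\mathbf T:\quad 0\longrightarrow S^3A\longrightarrow S^2A\otimes B\longrightarrow A\otimes\bigwedge\nolimits^2B\longrightarrow\bigwedge\nolimits^3B\longrightarrow0.$$
We have $H_0(\mathbf T)=\bigwedge^3G$. Since $C=\operatorname{Coker}(B^*\to A^*)$, we also have $H^3(\mathbf T^*)=S^3C$. Multiplication by $g_1\wedge\dots\wedge g_{\rho-2}$ gives a morphism of complexes $\mathbf T\to\Lambda$. Applying $R\mathcal Hom(-,\mathcal O)$, we obtain a map
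$$\theta:\Lambda^\vee\longrightarrow S^3C.$$

We claim that $\theta$ is an isomorphism at each $\eta$. The minimal resolution (6) is a direct summand of the resolution given by $A_\eta\to B_\eta$. Let $\mathbf T'\subset\mathbf T_\eta$ be its third exterior power. The map $\mathbf T'\to\Lambda_\eta$ factors through the Koszul complex of $\bar z$, which is a resolution of $\Lambda_\eta$. In homological degree three, the map from $\mathbf T'$ to this Koszul complex is the identity of $R$. Hence the composite
$$\operatorname{Ext}^3_R(\Lambda_\eta,R)\overset{\theta_\eta}{\longrightarrow}H^3(\mathbf T_\eta^*)\longrightarrow H^3(\mathbf T'^*)=\kappa$$
is an isomorphism. The source and the target of $\theta_\eta$ both have length one, which proves the claim.

By Lemma 4.2, there is a map $S^3C\to\bigoplus_Y\nu_*\mathcal O_{\widetilde Y}$ which is an isomorphism at each $\eta$. Its composite with $\theta$ has a kernel with finite support. This kernel is zero, so we obtain (5). ∎

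**Theorem 4.4.** *Let $X\subset\mathbb P^r$ be a nondegenerate, locally Cohen–Macaulay threefold with*
$$H^1(\mathcal O_X(-1))=H^2(\mathcal O_X(-2))=0.$$
*Assume that a general hyperplane section of $X$ has at most rational singularities. Then $\operatorname{reg}X\le d-e+1$.*

*Proof.* We check the assumptions of Theorem 2.3. By Lemma 4.2, $\dim\Gamma\le1$. The ideal $\mathfrak a$ annihilates $M/M_1$, hence $Q_2$. The ideal $\mathfrak b$ annihilates $M/M_2$, hence $Q_3$. In particular $M/M_2$ has finite support. Consider the maps
$$V\otimes S^2V\otimes H^0\big((\mathcal O/\mathfrak a)(m-3)\big)\longrightarrow S^3V\otimes H^0\big((\mathcal O/\mathfrak b)(m-3)\big)\longrightarrow H^0(Q_3(m)).$$
The first is surjective by Proposition 4.3. The second is surjective because it is induced by a surjection of sheaves with finite support. Since $\mathfrak aQ_2=0$, the composite factors through $V\otimes H^0(Q_2(m-1))$. So this space surjects onto $H^0(Q_3(m))$, as required. ∎

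**Corollary 4.5.** *Every nondegenerate projective threefold with rational singularities, and in particular every smooth one, satisfies*
$$\operatorname{reg}X\le\deg X-\operatorname{codim}X+1.$$

*Proof.* Rational singularities are Cohen–Macaulay, and they pass to general hyperplane sections. If $\mu:\widetilde X\to X$ is a resolution, then
$$H^i(X,\mathcal O_X(-i))=H^i(\widetilde X,\mu^*\mathcal O_X(-i)).$$
The right side vanishes for $i=1,2$ by the Kawamata–Viehweg theorem [L2, Theorem 4.3.1], since $\mu^*\mathcal O_X(1)$ is nef and big. Now apply Theorem 4.4. ∎

## References

[A] M. Artin, *On isolated rational singularities of surfaces*, Amer. J. Math. 88 (1966), 129–136.

[B-E] R. Beheshti and D. Eisenbud, *Fibers of generic projections*, Compos. Math. 146 (2010), 435–456.

[Be] M.-A. Bertin, *On the regularity of varieties having an extremal secant line*, J. Reine Angew. Math. 545 (2002), 167–181.

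[E-G] D. Eisenbud and S. Goto, *Linear free resolutions and minimal multiplicity*, J. Algebra 88 (1984), 89–133.

[G] M. Green, *Generic initial ideals*, in: Six lectures on commutative algebra, Progr. Math. 166, Birkhäuser, 1998, 119–186.

[G-L-P] L. Gruson, R. Lazarsfeld and C. Peskine, *On a theorem of Castelnuovo, and the equations defining space curves*, Invent. Math. 72 (1983), 491–506.

[H-K] J. I. Han and S. Kwak, *Surface counterexamples to the Eisenbud–Goto conjecture*, Trans. Amer. Math. Soc. 377 (2024).

[Kr] W. Krull, *Parameterspezialisierung in Polynomringen*, Arch. Math. 1 (1948), 56–64.

[Kw1] S. Kwak, *Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4*, J. Algebraic Geom. 7 (1998), 195–206.

[Kw2] S. Kwak, *Castelnuovo–Mumford regularity bound for smooth threefolds in $\mathbb P^5$ and extremal examples*, J. Reine Angew. Math. 509 (1999), 21–34.

[K-P] S. Kwak and J. Park, *A bound for Castelnuovo–Mumford regularity by double point divisors*, arXiv:1406.7404.

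[L1] R. Lazarsfeld, *A sharp Castelnuovo bound for smooth surfaces*, Duke Math. J. 55 (1987), 423–429.

[L2] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[Ma] J. Mather, *Generic projections*, Ann. of Math. 98 (1973), 226–245.

[M-P] J. McCullough and I. Peeva, *Counterexamples to the Eisenbud–Goto regularity conjecture*, J. Amer. Math. Soc. 31 (2018), 473–496.

[Mu] D. Mumford, *Pathologies III*, Amer. J. Math. 89 (1967), 94–104.

[N-T] D. V. Nhi and N. V. Trung, *Specialization of modules*, Comm. Algebra 27 (1999), 2959–2978.

[N] W. Niu, *Castelnuovo–Mumford regularity bounds for singular surfaces*, Math. Z. 280 (2015), 609–620.

[N-P1] W. Niu and J. Park, *A Castelnuovo–Mumford regularity bound for scrolls*, J. Algebra 488 (2017), 388–402.

[N-P2] W. Niu and J. Park, *A Castelnuovo–Mumford regularity bound for threefolds with rational singularities*, arXiv:2203.04601.

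[P] H. Pinkham, *A Castelnuovo bound for smooth surfaces*, Invent. Math. 83 (1986), 321–332.

[R1] Z. Ran, *Local differential geometry and generic projections of threefolds*, J. Differential Geom. 32 (1990), 131–137.

[R2] Z. Ran, *The (dimension+2)-secant lemma*, Invent. Math. 106 (1991), 65–71.

[S] A. Seidenberg, *The hyperplane sections of normal varieties*, Trans. Amer. Math. Soc. 69 (1950), 357–386.
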